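# The Shafarevich conjecture for Fano threefolds of Picard number one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which of the 17 families of Fano threefolds of Picard number one satisfy the Shafarevich conjecture. We prove it for prime Fano threefolds of genus 6 and 8. We show that it fails in genus 9, 10 and 12, even up to geometric isomorphism. In particular, there are infinitely many geometrically distinct smooth Fano threefolds over $\mathbb Z$.

## 1. Introduction

Let $K$ be a number field and $S$ a finite set of finite places. A Fano variety over $K$ has *good reduction outside $S$* if it is the generic fibre of a smooth proper $\mathcal O_{K,S}$-scheme with Fano fibres. A family of Fano varieties *satisfies the Shafarevich conjecture* if, for all $K$ and $S$, its members over $K$ with good reduction outside $S$ form finitely many $K$-isomorphism classes.

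Fano threefolds of geometric Picard number one form 17 families. Seven have index at least 2. The other ten consist of the *prime* Fano threefolds, which have index 1 and genus $g=\frac12(-K_X)^3+1\in\{2,\dots,10,12\}$. Javanpeykar and Loughran asked whether all 17 satisfy the Shafarevich conjecture [JL1, Question 1.6].

**Previous results.** The conjecture was known in the following cases:

- index at least 2, and genus 2, 4 and 5 (Javanpeykar–Loughran [JL1, JL2]);
- genus 3 (Licht [Li]);
- genus 7 (Ito–Kanemitsu–Takamatsu–Tanaka [IKTT1]).

The last four authors also showed that it fails in genus 12 [IKTT2]. Their counterexamples are infinitely many $K$-forms of one geometric variety, and require $10\in\mathcal O_{K,S}^\times$. The same paper proves that a smooth prime Fano threefold of genus 12 exists over $\mathbb Z$.

This left open the genera 6, 8, 9 and 10, as well as finiteness up to $\overline{\mathbb Q}$-isomorphism in genus 12. We settle all of these.

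**Theorem A.** *Prime Fano threefolds of genus 6 and of genus 8 satisfy the Shafarevich conjecture.*

**Theorem B.** *Let $(g,S)$ be one of $(9,\{3\})$, $(10,\{2\})$, $(12,\emptyset)$. There are infinitely many prime Fano threefolds of genus $g$ over $\mathbb Q$ with good reduction outside $S$ which are pairwise non-isomorphic over $\overline{\mathbb Q}$.*

These sets $S$ have the smallest possible size. In genus 9 and 10 we have $h^{1,2}\ne0$, so there is no smooth proper model over $\mathbb Z$, by Abrashkin and Fontaine [Ab, Fo].

Together with the previous results, this gives a complete classification.

**Corollary C.** *A family of Fano threefolds of Picard number one satisfies the Shafarevich conjecture if and only if it is not the family of prime Fano threefolds of genus 9, 10 or 12.*

In genus 6 and 8 the intermediate Jacobian map has positive-dimensional fibres, so the Torelli method of [JL1] does not suffice. One must also control the integral points on the fibres. In genus 6 we use the following result.

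**Theorem D.** *Let $\widetilde Y$ be the double EPW surface of any Lagrangian with no decomposable vectors. Then $\widetilde Y$ has a finite morphism to an abelian variety whose image contains no translate of a nonzero abelian subvariety. If $\widetilde Y$ is defined over a number field, it has finitely many points over each finite extension of that field.*

In particular, a smooth EPW surface contains no rational curve. The existence of such curves was left open in [DK3].

Sections 2–5 prove Theorems A and D. Sections 6–7, which are independent of them, prove Theorem B.

## 2. Arithmetic preliminaries

A *number ring* is a ring $\mathcal O_{K,S}\subset\overline{\mathbb Q}$. We use the following theorems. In the first two, $R\subset\mathbb C$ is a normal finitely generated ring.

- **(H)** $\operatorname{Spec}R$ has finitely many finite étale covers of each degree (Hermite–Minkowski; see [Fa1]).
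- **(F1)** The moduli scheme of abelian varieties of fixed dimension, with a polarisation of fixed degree and a level $n\geq3$ structure, has finitely many $R$-points [Fa1].
- **(F2)** A closed subvariety of an abelian variety over a number field has finitely many rational points if it geometrically contains no translate of a nonzero abelian subvariety [Fa2, Theorem 1].
- **(F3)** Any finite type model, over a number ring, of the complement of an ample divisor in an abelian variety has finitely many integral points [Fa2, Corollary 6.2].

Let $\mathcal M_g$ be the stack of prime Fano threefolds of genus $g$. It is algebraic and of finite type over $\mathbb Z$, with affine diagonal. A threefold of genus $g$ with good reduction outside $S$ gives an object of $\mathcal M_g(\mathcal O_{K,S})$. See [JL1, Lemmas 3.3, 3.5 and 4.5].

We freely spread out morphisms, vector bundles and constructible conditions on finitely presented stacks from $\mathbb Q$ to some $\mathbb Z[1/N]$ [Ry, Appendix B]. The next lemma is standard; compare [JL3].

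**Lemma 2.1.** *Let $\mathcal Y$ be a finitely presented algebraic stack over $\mathbb Z$ such that $\mathcal Y_{\mathbb Q}$ has finite diagonal. There is an $N$ such that the following holds for every number ring $O\ni 1/N$, with fraction field $K$.*

1. *There is a finite étale extension $O'/O$ of number rings such that any two objects of $\mathcal Y(O)$ that are isomorphic over $\overline{\mathbb Q}$ are isomorphic over $O'$.*
2. *The objects of $\mathcal Y(O)$ in a given $\overline{\mathbb Q}$-isomorphism class form finitely many $K$-isomorphism classes.*

*Proof.* Finite group schemes in characteristic zero are étale, so the diagonal of $\mathcal Y_{\mathbb Q}$ is unramified. Choose $N$ so that the diagonal is finite and unramified over $\mathbb Z[1/N]$. Let $n$ bound the degrees of its fibres.

For $y,y'\in\mathcal Y(O)$, the closure of any point of the generic fibre of $\operatorname{Isom}(y,y')$ is finite étale of degree at most $n$ over $O$. By (H), a single Galois cover $O'$ splits all such covers. This proves (1).

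Let $K'$ be the fraction field of $O'$. By (1), the classes in (2) inject into the finite set $H^1(\operatorname{Gal}(K'/K),\operatorname{Aut}(y_{K'}))$. ∎

## 3. Double EPW surfaces

Let $V$ be a six-dimensional vector space in characteristic zero, with a volume form. The wedge product is a symplectic form on $\wedge^3V$. Let $B\subset\wedge^3V$ be a Lagrangian which, over the algebraic closure, contains no nonzero decomposable vector.

On the space of lines $\mathbb P(V)$, put $\mathcal Q=(V\otimes\mathcal O)/\mathcal O(-1)$. The spaces $\mathcal F_v=v\wedge\wedge^2V$ form a Lagrangian subbundle
$$\mathcal F\cong(\wedge^2\mathcal Q)(-1)\subset\wedge^3V\otimes\mathcal O,\qquad\det\mathcal F\cong\mathcal O(-6).$$
The *EPW surface* is
$$Y=\{[v]:\dim(B\cap\mathcal F_v)\ge2\}.$$
By O'Grady's results (see [DK4, §5]), $Y$ is a normal integral surface. Its smooth locus $Y^\circ$ is the locus where this dimension equals 2, and $Y\setminus Y^\circ$ is finite.

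On $Y^\circ$ consider the rank two bundle $\mathcal R=B\cap\mathcal F$ and the line bundle $\kappa=(\det\mathcal R)(3)$. The symplectic form induces a perfect pairing
$$(B\otimes\mathcal O)/\mathcal R\ \times\ \mathcal F/\mathcal R\longrightarrow\mathcal O. \tag{3.1}$$
Once a generator of $\det B$ is chosen, the determinant of (3.1) is an isomorphism $\kappa^{-2}\cong\mathcal O$. It defines an étale double cover
$$\pi:\widetilde Y^\circ=\operatorname{Spec}(\mathcal O\oplus\kappa^{-1})\to Y^\circ,$$
and $\pi^*\kappa$ is trivial. Let $\widetilde Y$ be the normalisation of $Y$ in $\widetilde Y^\circ$.

The next statement is a version of Logachev's tangent bundle theorem for surfaces of conics (see [DIM, §5.3]). We give a direct proof that needs no genericity assumption.

**Proposition 3.1.** $T_{Y^\circ}\cong\mathcal R\otimes\kappa$.

*Proof.* Put $\mathcal P=\mathcal R(1)\subset\wedge^2\mathcal Q$. For $\alpha\in\wedge^4\mathcal Q$, define $\iota_\alpha:\wedge^2\mathcal Q\to\mathcal Q\otimes\det\mathcal Q$ by
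$$\iota_\alpha(a\wedge b)=a\otimes(\alpha\wedge b)-b\otimes(\alpha\wedge a).$$
The formula
$$\Phi\big(\eta\otimes(\eta_1\wedge\eta_2)\big)=\iota_{\eta\wedge\eta_1}(\eta_2)-\iota_{\eta\wedge\eta_2}(\eta_1)$$
defines a morphism
$$\Phi:\ \mathcal R\otimes\kappa=\mathcal P\otimes\det\mathcal P\longrightarrow\mathcal Q\otimes\det\mathcal Q=T_{\mathbb P(V)}|_{Y^\circ}.$$
We check at each geometric point $[v]$ that $\Phi$ is an isomorphism onto the tangent space of $Y^\circ$.

Since $B$ has no decomposable vectors, every nonzero member of the pencil $\mathcal P_v\subset\wedge^2(V/v)$ has rank 4. By Kronecker's normal form for skew pencils, there is a basis $e_1,e_2,f_1,f_2,f_3$ of $V/v$ in which $\mathcal P_v$ is spanned by
$$\eta_1=e_1\wedge f_1+e_2\wedge f_2,\qquad\eta_2=e_1\wedge f_2+e_2\wedge f_3.$$
Trivialise $\det(V/v)$ by this basis. Then 4-vectors become linear forms on $V/v$, and
$$\eta_1\wedge\eta_1=-2f_3^*,\qquad\eta_1\wedge\eta_2=f_2^*,\qquad\eta_2\wedge\eta_2=-2f_1^*.$$

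Take an arc $v(t)$ in $Y^\circ$ with tangent vector $w\in V/v$, and a section $v(t)\wedge\eta(t)$ of $\mathcal R$. Its derivative $w\wedge\eta+v\wedge\dot\eta$ lies in $B$. Pairing it with $v\wedge\eta'\in B$ gives $w\wedge\eta\wedge\eta'=0$ in $\det(V/v)$, for all $\eta,\eta'\in\mathcal P_v$. So the tangent space lies in $\langle e_1,e_2\rangle$, and equals it by dimension.

On the other hand, with $\det\mathcal P_v$ trivialised by $\eta_1,\eta_2$, the map $\Phi$ sends $\eta_1$ to $-3e_2$ and $\eta_2$ to $3e_1$. ∎

Taking determinants gives $\kappa^{-1}\cong\omega_{Y^\circ}(-3)$. The only units on $Y^\circ$ are constants, so geometrically an étale double cover of $Y^\circ$ is determined by its line bundle. Hence $\widetilde Y$ is geometrically the *double EPW surface* of [DK4, Theorem 5.2], whose structure sheaf pushes forward to $\mathcal O_Y\oplus\omega_Y(-3)$. By that theorem, $\widetilde Y$ is geometrically integral and has only ordinary double points.

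**Proof of Theorem D.** Work over an algebraic closure. Let $\Sigma\to\widetilde Y$ be the minimal resolution and $a:\Sigma\to J$ its Albanese morphism. The exceptional curves are rational, so $a$ factors through $\widetilde Y$.

Proposition 3.1 gives $T_{\widetilde Y^\circ}\cong\pi^*\mathcal R\subset B\otimes\mathcal O$. Dualising, we obtain a map
$$B^\vee\to H^0(\widetilde Y^\circ,\Omega^1)=H^0(\Sigma,\Omega^1).$$
The equality holds because one-forms extend to resolutions of quotient singularities. Let $\lambda:\operatorname{Lie}J\to B$ be the transpose. By construction, for every $y\in\widetilde Y^\circ$,
$$\lambda\circ da_y:T_y\widetilde Y^\circ\to B\quad\text{is an isomorphism onto }\mathcal R_{\pi(y)}. \tag{3.2}$$
So $a$ is unramified on $\widetilde Y^\circ$, and $\widetilde Y\to J$ is finite.

If $[v]\ne[w]$, then $\mathcal F_v\cap\mathcal F_w=v\wedge w\wedge V$ consists of decomposable vectors. Therefore
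$$\mathcal R_v\cap\mathcal R_w=0. \tag{3.3}$$

Suppose that $a(\Sigma)$ contains a translate of a nonzero abelian subvariety $J_0$. Since $\widetilde Y\setminus\widetilde Y^\circ$ is finite, some irreducible subvariety $Z\subset\widetilde Y^\circ$ dominates this translate. For general $y\in Z$ we have $da_y(T_yZ)=\operatorname{Lie}J_0$. By (3.2), the fixed subspace $\lambda(\operatorname{Lie}J_0)$ is nonzero and lies in $\mathcal R_{\pi(y)}$ for all such $y$. This contradicts (3.3).

The assertion about rational points now follows from (F2). ∎

## 4. Genus 6

### 4.1. Gushel–Mukai data

In characteristic zero, prime Fano threefolds of genus 6 are the smooth Gushel–Mukai threefolds. We recall the results of Debarre and Kuznetsov that we need, from [DK1, §2 and Theorems 3.6, 3.16] and, for families, [DK3, §§3–4]. We suppress twists by line bundles from the base, which will be trivial in our application.

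A family of such threefolds functorially determines vector bundles $W$ and $V_5\subset V_6$, of ranks 8, 5 and 6, and maps
$$\mu:W\to\wedge^2V_5,\qquad\mathbf q:V_6\to\operatorname{Sym}^2W^\vee.$$
The threefold is cut out in $\mathbb P(W)$ by the quadrics $\mathbf q(V_6)$. Locally choose a generator $v_0$ of a complement to $V_5$, and put $q=\mathbf q(v_0)$. Define
$$A=\{\xi+v_0\wedge\mu(w)\ :\ \xi\in\wedge^3V_5,\ w\in W,\ \ \xi\wedge\mu(w')+q(w,w')=0\ \text{ for all }w'\in W\}. \tag{4.1}$$
Then the following hold.

- **(G1)** At every geometric point, $\dim\ker\mu\le1$ and $q$ is nondegenerate on $\ker\mu$.
- **(G2)** $A$ is a Lagrangian subbundle of $\wedge^3V_6$, independent of $v_0$, whose geometric fibres have no decomposable vectors.
- **(G3)** Over an algebraically closed field of characteristic zero, $(V_6,V_5,A)$ determines the threefold, and $\dim(A\cap\wedge^3V_5)=2+\dim\ker\mu$.

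The universal data on $\mathcal M_{6,\mathbb Q}$, together with (G1) and (G2), spread out to $\mathcal M_{6,\mathbb Z[1/N]}$ for some $N$.

Let $U$ be the open subscheme of the Lagrangian Grassmannian of $\wedge^3\mathbb Z^6$ parametrising Lagrangians with no decomposable vectors. The points of $U_{\mathbb Q}$ are GIT-stable for $\mathrm{PGL}_6$ [OG1]. So the action is proper, and $[U/\mathrm{PGL}_6]_{\mathbb Q}$ has finite diagonal.

The main theorem of [DK3] presents $\mathcal M_{6,\mathbb Q}$ as $[\widehat S/\mathrm{PGL}_6]$, where $\widehat S$ is the canonical Deligne–Mumford stack of a closed subscheme of $U_{\mathbb Q}\times\mathbb P^5$. Thus $\mathcal M_{6,\mathbb Q}$ is separated. Its diagonal is affine and proper, hence finite.

### 4.2. Finiteness of Lagrangians

The following argument adapts André's Kuga–Satake method [An].

**Proposition 4.1.** *For any number ring $O$, the set $U(O)$ meets only finitely many $\mathrm{PGL}_6(\overline{\mathbb Q})$-orbits.*

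*Proof.* O'Grady's period map is a $\mathrm{PGL}_6$-invariant algebraic morphism $\wp:U_{\mathbb C}\to G\backslash\mathbb D$. Here $\mathbb D$ is the period domain of a lattice of signature $(2,20)$ and $G$ is an arithmetic group. The nonempty fibres of $\wp$ are single orbits [OG2, Theorem 1.3].

The map $\wp$ lifts analytically locally to $\mathbb D$. Indeed, near a given $A$, choose a fixed $V_5$ with $A\cap\wedge^3V_5=0$. The nearby triples $(V_6,V_5,A)$ define a family of smooth Gushel–Mukai sixfolds, and the period map of this family is $\wp$ [DK2, §5].

For a sufficiently small torsion-free normal subgroup $G'\subset G$ of finite index, the Kuga–Satake construction gives a map $G'\backslash\mathbb D\to\mathcal A_{\mathbb C}$ with finite fibres, where $\mathcal A$ is a moduli scheme as in (F1) [De, An]. This map is algebraic by Borel's theorem [Bo].

Let $U'$ be the normalisation of the reduced fibre product $U_{\mathbb C}\times_{G\backslash\mathbb D}(G'\backslash\mathbb D)$. Over a ball on which $\wp$ lifts, this fibre product is a finite union of graphs of holomorphic maps. Its normalisation is the disjoint union of the distinct graphs. So $U'\to U_{\mathbb C}$ is finite étale and surjective. Each fibre of $U'\to\mathcal A_{\mathbb C}$ maps into finitely many orbits in $U_{\mathbb C}$.

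Spread out the cover $U'\to U_{\mathbb C}$ and the morphism $U'\to\mathcal A_{\mathbb C}$ over a normal finitely generated ring $R$ with $O\subset R\subset\mathbb C$. By (H), all points of $U(O)$ lift to $U'(R')$ for a single finite étale extension $R'\subset\mathbb C$ of $R$. By (F1), $\mathcal A(R')$ is finite. So $U(O)$ meets finitely many complex orbits. Finally, algebraic points in the same complex orbit lie in the same $\overline{\mathbb Q}$-orbit. ∎

### 4.3. A parity lemma

The cover $\widetilde Y\to Y$ is branched at the singular points of $Y$, so the Chevalley–Weil theorem does not apply to it directly. The next lemma deals with this. It is an arithmetic form of the observation in [DK3] that the ideal of the Lagrangian special locus is a square.

**Lemma 4.2.** *Consider data as in §4.1 over a discrete valuation ring, satisfying (G1) and (G2), with $\mu$ injective. Put $F=\wedge^3V_5$. Then the determinant of the pairing between $A/(A\cap F)$ and $F/(A\cap F)$ has even valuation.*

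*Proof.* This valuation is the length of the torsion submodule of the cokernel of
$$A\to F^\vee=\wedge^3V_6/F\cong\wedge^2V_5.$$
By (4.1), the image of this map is $\mu(W')$, where
$$W'=\{w\in W:\ q(w,\cdot)\in\operatorname{im}\mu^\vee\}.$$

Let $\varpi$ be a uniformiser. By (G1), the elementary divisors of $\mu$ are $1,\dots,1,\varpi^k$ for some $k\ge0$. Let $w_1,\dots,w_8$ be a corresponding basis of $W$. Then
$$W'=\{w:\ q(w,w_8)\equiv0\bmod\varpi^k\}.$$
If $k>0$, then $q(w_8,w_8)$ is a unit by (G1). So in all cases $W/W'$ has length $k$. The torsion of $\operatorname{coker}\mu$ also has length $k$. The total length is $2k$. ∎

### 4.4. Proof of Theorem A in genus 6

By Lemma 2.1(2), it suffices to show that $\mathcal M_6(O)$ contains finitely many $\overline{\mathbb Q}$-isomorphism classes. We may assume that $O$ is a principal ideal domain in which 2 and all the integers $N$ above are invertible. Let $K$ be its fraction field.

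For $X\in\mathcal M_6(O)$, trivialise the bundles of §4.1. This gives a point $A\in U(O)$. By Proposition 4.1, we need only treat those $X$ for which $A$ lies in the geometric orbit of a fixed $A_0\in U(O)$.

Apply Lemma 2.1(1) to $[U/\mathrm{PGL}_6]$. We obtain a number ring $O'$, independent of $X$, such that $\gamma A=A_0$ for some $\gamma\in\mathrm{PGL}_6(O')$. Let $K'$ be the fraction field of $O'$, and put
$$y=[\gamma V_5]\in\mathbb P(V_6^\vee)(K').$$

The wedge pairing identifies $\wedge^3V_6$ with $\wedge^3V_6^\vee$ and preserves decomposability. It takes $A_0$ to $B=A_0^\perp$, and $\wedge^3(\gamma V_5)$ to $\mathcal F_y$. Form $Y$ and $\widetilde Y$ over $K$ for this $B$, using an $O$-generator of $\det B$. By (G3), $y$ lies in $Y(K')$ and determines $X_{\overline{\mathbb Q}}$. We must show that only finitely many points $y$ occur.

Since $Y\setminus Y^\circ$ is finite, we may assume $y\in Y^\circ$. Then $\mu$ is injective by (G3). The fibre of $\pi$ over $y$ is obtained by adjoining a square root of the determinant of (3.1).

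At a prime $\mathfrak p$ of $O'$, lift $\gamma$ to $\mathrm{GL}_6(O'_{\mathfrak p})$ and compute this determinant in integral bases. The isomorphism $\det\mathcal F\cong\mathcal O(-6)$ is defined over $\mathbb Z$. So, up to squares and $\mathfrak p$-units, we obtain the determinant of Lemma 4.2, which has even valuation. Since $\mathfrak p\nmid2$, the fibre $\pi^{-1}(y)$ is unramified at $\mathfrak p$.

By (H), all these points $y$ lift to $\widetilde Y(K'')$ for a single number field $K''$. This set is finite by Theorem D. ∎

## 5. Genus 8

We combine two known geometric results with (F3). Let $\mathcal C$ be the stack of Fano threefolds of Picard number 1, index 2 and degree 3, that is, of smooth cubic threefolds. For a cubic $Y$ over $\overline{\mathbb Q}$, let $M_Y$ be the moduli space of stable rank two vector bundles on $Y$ with $c_1=0$ and $c_2=2$.

**(a)** The Pfaffian cubic defines a morphism $\rho:\mathcal M_{8,\mathbb Q}\to\mathcal C_{\mathbb Q}$. The fibre of $\rho$ over $Y$ has a morphism to $M_Y$, given by the twisted cokernel $E$ of the Pfaffian matrix. The pair $(Y,E)$ determines the threefold over $\overline{\mathbb Q}$. This is due to Kuznetsov [Ku, Theorems 2.2 and 2.9], following Iliev–Markushevich and Markushevich–Tikhomirov.

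**(b)** Over $\mathbb C$, the second Chern class identifies the Gieseker compactification $\overline M_Y$ with a blow-up of the intermediate Jacobian $(J,\theta)$ along a smooth surface. It identifies $M_Y$ with the complement of the divisor $F+F$, where $F\subset J$ is the Fano surface of lines. This is due to Druel [Dr]; see [Be, Theorem 6.3 and Corollary 6.4].

The class of $F$ is $\theta^3/3!$. Its Pontryagin square is a positive multiple of $\theta$, so $F+F$ is ample. The morphism $\overline M_Y\to J$ is an Albanese morphism, so it is defined over $\overline{\mathbb Q}$. Hence $M_Y$ is the complement of an ample divisor in an abelian variety over $\overline{\mathbb Q}$.

**Proof of Theorem A in genus 8.** Both $\mathcal M_{8,\mathbb Q}$ and $\mathcal C_{\mathbb Q}$ have finite diagonal [JL1, Lemma 3.8]. Choose $N$ so that $\rho$ extends over $\mathbb Z[1/N]$ and Lemma 2.1 applies to both stacks. It suffices to show that $\mathcal M_8(O)$ contains finitely many geometric isomorphism classes when $1/N\in O$.

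By [JL1, Theorem 1.1], the cubics $\rho(X)$ for $X\in\mathcal M_8(O)$ lie in finitely many geometric classes. Fix a representative $Y\in\mathcal C(O)$ of one class, and put
$$\mathcal G=\mathcal M_{8,\mathbb Z[1/N]}\times_{\mathcal C}\operatorname{Spec}O.$$
By Lemma 2.1(1), every $X$ with $\rho(X)$ in this class lifts to $\mathcal G(O')$, for a fixed $O'$.

The morphism $\mathcal G_{\overline{\mathbb Q}}\to M_Y$ from (a) spreads out over a number ring $O''\supset O'$. So these threefolds give $O''$-points of a fixed model of $M_Y$. There are finitely many such points by (F3), and by (a) each of them determines $X_{\overline{\mathbb Q}}$. ∎

## 6. Constructing threefolds of genus 9, 10 and 12

We reverse Iskovskikh's double projection from a line [IP, §4.3]. Such links are used in mixed characteristic in [IKTT1, IKTT2]. We include a proof, because we need the construction for special curves and in every characteristic.

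Let $Y$ be one of the following threefolds over an algebraically closed field. We have $\operatorname{Pic}Y=\mathbb ZH$ and $-K_Y=rH$.

| $g$ | $Y$ | $r$ | $H^3$ | $\deg\Gamma$ | genus of $\Gamma$ |
|---|---|---|---|---|---|
| 9 | $\mathbb P^3$ | 4 | 1 | 7 | 3 |
| 10 | smooth quadric in $\mathbb P^4$ | 3 | 2 | 7 | 2 |
| 12 | quintic del Pezzo threefold in $\mathbb P^6$ | 2 | 5 | 5 | 0 |

Call a smooth connected curve $\Gamma\subset Y$ with these invariants *admissible* if $\mathcal I_\Gamma(r)$ is globally generated and $H^0(Y,\mathcal I_\Gamma(r-1))\ne0$. Let $Z$ be the blow-up of $Y$ along $\Gamma$, with exceptional divisor $E$. Put $M=(2r-1)H-2E$.

**Proposition 6.1.** *If $\Gamma$ is admissible, then, in any characteristic,*
$$X(\Gamma)=\operatorname{Proj}\bigoplus_{m\geq0}H^0(Z,mM)$$
*is a smooth prime Fano threefold of genus $g$. It contains a line $\ell$ such that $(Y,\Gamma)$ is recovered canonically from $(X(\Gamma),\ell)$.*

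*Proof.* The divisor $D=-K_Z=rH-E$ is base point free. The blow-up formulas give
$$D^3=2g-6,\qquad D^2H=2g-9,\qquad DH^2=2g-14,\qquad D^2E\geq12.$$
Choose an effective divisor $F\sim(r-1)H-E=D-H$. Then
$$D^2F=3,\qquad DF^2=-2. \tag{6.1}$$

*The divisor $F$ is prime.* As $D$ is nef, each component $F'$ of $F$ satisfies $D^2F'\le3$. So $F'$ is neither $E$ nor the pullback of a surface not containing $\Gamma$. Hence $F'\sim aH-bE$ with $b\ge1$. The coefficients $b$, counted with multiplicity, add up to 1, which proves the claim.

*The flop.* Let $c$ be a curve with $D\cdot c=0$. It is not a fibre of $E\to\Gamma$, so $F\cdot c=-H\cdot c<0$, and therefore $c\subset F$. Since $D^2F>0$, the birational contraction defined by $D$ contracts no divisor.

If this contraction is nontrivial, let $Z^+$ be its flop. The flop exists and is a smooth projective threefold, by [Ko1] in characteristic zero and [Ta] in positive characteristic. Otherwise put $Z^+=Z$. In both cases $Z^+$ has Picard number two, and $D^+=-K_{Z^+}$ is nef and big.

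Let $F^+$ be the strict transform of $F$. The equalities (6.1) hold for $D^+$ and $F^+$, because a general member of $|D|$ avoids the flopping curves.

*The second contraction.* One ray of $\overline{NE}(Z^+)$ is spanned by a flopped curve, or by a fibre of $E\to\Gamma$ if there was no flop. The divisor $F^+$ is positive on this ray. It is not nef, since $D^+(F^+)^2<0$. So it is negative on the other ray. That ray is $K_{Z^+}$-negative, and its contraction $\sigma:Z^+\to X$ has exceptional locus contained in $F^+$.

By the Mori–Kollár classification [Ko2, Theorem 1.1], there are two possibilities. Either $\sigma$ contracts $F^+$ to a point, in which case $(D^+)^2F^+\in\{1,2,4\}$, or $X$ is smooth and $\sigma$ is the blow-up of a smooth curve $\ell$. By (6.1) we are in the second case. Moreover,
$$2g(\ell)-2=D^+(F^+)^2=-2,\qquad -K_X\cdot\ell+2-2g(\ell)=(D^+)^2F^+=3.$$
So $\ell$ is rational and $-K_X\cdot\ell=1$. As $X$ has Picard number one, it is a Fano threefold of index one. Its degree is $(-K_X)^3=D^3+4=2g-2$.

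The divisor $\sigma^*(-K_X)=D^++F^+$ is the strict transform of $M$. Hence
$$H^0(Z,mM)=H^0(X,-mK_X)\qquad(m\geq0), \tag{6.2}$$
and $X=X(\Gamma)$. To recover $(Y,\Gamma)$, blow up $\ell$, flop the $K$-trivial curves, and contract the remaining extremal ray. ∎

Now let $Y$ be smooth and projective over a base $T$, with fibres as in the table. Let $\Gamma\subset Y$ be a smooth family of curves with admissible geometric fibres. For $t\in T$, the formula in Proposition 6.1 defines a threefold $X_t=X(\Gamma_t)$ over the residue field of $t$.

**Lemma 6.2.** *Suppose that $T$ is the spectrum of a discrete valuation ring, or an integral variety over $\mathbb Q$. Then the $X_t$ are the fibres of a smooth projective $T$-scheme.*

*Proof.* There is an $e\geq1$ such that, for every $t$, the ring $\bigoplus_mH^0(X_t,-meK)$ is generated in degree one and $-meK$ has no higher cohomology for $m\geq1$. Over a discrete valuation ring there are only two fibres, so any sufficiently divisible $e$ works. In characteristic zero take $e=1$, by Kodaira vanishing and projective normality of the anticanonical model [IP].

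We have $\chi(\mathcal O_{X_t})=1$ in every characteristic [JL1, Lemma 3.2]. By Riemann–Roch and (6.2), $h^0(Z_t,meM)$ is therefore independent of $t$.

Let $f:Z\to T$ be the blown-up family. By Grauert's theorem, the sheaves $f_*\mathcal O(meM)$ are locally free and commute with base change. By Nakayama's lemma, their direct sum is generated in degree one. Its relative Proj is flat and projective over $T$, with the smooth fibres $X_t$. ∎

**Lemma 6.3.** *Let $T$ be a geometrically integral variety of dimension $n$ over $\mathbb Q$. Suppose that for each $t\in T(\mathbb C)$ the set*
$$I_t=\{t'\in T(\mathbb C):(Y_{t'},\Gamma_{t'})\cong(Y_t,\Gamma_t)\}$$
*has Zariski closure of dimension at most $n-2$. If $\Lambda\subset T(\mathbb Q)$ is Zariski dense, then the $X_t$ with $t\in\Lambda$ lie in infinitely many $\overline{\mathbb Q}$-isomorphism classes.*

*Proof.* Suppose not. Then there is a threefold $X_0$ over $\overline{\mathbb Q}$ such that $X_t\cong X_0$ for a Zariski dense set of $t$. Consider the scheme of isomorphisms between $X_0\times T$ and the family of Lemma 6.2. It is of finite type, so its image in $T_{\overline{\mathbb Q}}$ contains the generic point.

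Choose $t\in T(\mathbb C)$ lying over the generic point. Then $X_t\cong X_{0,\mathbb C}$. The Hilbert scheme of lines on $X_0$ has dimension one [KPS, §2.2]. So the line $\ell$ of Proposition 6.1 is defined over an algebraically closed subfield $k\subset\mathbb C$ of transcendence degree at most one. By the same proposition, $(Y_t,\Gamma_t)$ has a model over $k$.

It follows that $I_t$ contains every $\operatorname{Aut}(\mathbb C/k)$-conjugate of $t$. The Zariski closure of these conjugates has dimension $\operatorname{trdeg}_k k(t)\ge n-1$, a contradiction. ∎

## 7. Proof of Theorem B

For each $g$ we construct a family of admissible curves over a scheme $T$ over $\mathbb Z[S^{-1}]$, with two properties:

1. $T(\mathbb Z[S^{-1}])$ is Zariski dense in $T_{\mathbb Q}$;
2. $T_{\mathbb Q}$ satisfies the hypothesis of Lemma 6.3.

This suffices. For an integral point $t$, Lemma 6.2 over $\mathbb Z_{(p)}$ gives a smooth Fano model of $X_t$ at each $p\notin S$. These models glue over $\mathbb Z[S^{-1}]$ [JL1, Lemma 4.5]. Lemma 6.3 then gives infinitely many geometric isomorphism classes.

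In genus 9 and 10 we embed a fixed curve $C$, with a marked point $\infty$, by subspaces $W\subset H^0(C,7\infty)$. Write $W^j$ for the span of the $j$-fold products of elements of $W$. We use three observations.

**(i)** Suppose that $W$ contains 1, generates the coordinate ring of $C\setminus\{\infty\}$, and contains functions with pole orders 6 and 7. Then $W$ defines an embedding $\varphi$ of degree 7.

**(ii)** Suppose also that $W^{r-1}=H^0(C,7(r-1)\infty)$. Since $H^1(C,7(r-2)\infty)=0$, the ideal sheaf of $\varphi(C)$ in projective space is $r$-regular. Its twist by $r$ is therefore globally generated.

**(iii)** Suppose that $I_t$ is infinite. Since $\operatorname{Aut}(C)$ is finite, there are distinct parameters $t',t''$ and a linear automorphism $\alpha$ of $Y$ with $\alpha\circ\varphi_{t'}=\varphi_{t''}$. This forces $W_{t'}=W_{t''}$.

### 7.1. Genus 9

Let $C$ be the plane quartic $y^3=x^4-x$, which is smooth over $\mathbb Z[1/3]$. At its point at infinity, $x$ and $y$ have pole orders 3 and 4. For $(a,b)\in T=\mathbb G_m\times\mathbb A^1$ put
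$$\varphi_{a,b}=\big(1:x:x^2+ay:(x+b)y\big):C\to\mathbb P^3.$$
The pole orders in $W$ are $0,3,6,7$. Since $a$ is invertible, (i) shows that $\varphi_{a,b}$ is an embedding on every geometric fibre.

We have $y\in W^2$, and hence $xy\in W^2$ and $x^2y\in W^3$. Therefore
$$ay^2=y(x^2+ay)-x^2y\in W^3.$$
The space $W^2$ contains functions with pole orders $0,3,4,6,7,9,10,12,13,14$. Multiplying by $W$ and adding $y^2$, we find in $W^3$ the orders $0,3,4$ and all orders from 6 to 21. This gives $19=h^0(C,21\infty)$ distinct orders, so (ii) applies. The space of cubic forms has dimension 20, so the curve lies on a cubic. Hence it is admissible.

Since $y\notin W$, the space $W$ determines $a$ and $b$. By (iii), every $I_t$ is finite, as required for $n=2$. The integral points $(3^i,j)$, with $i,j\in\mathbb Z$, are Zariski dense.

### 7.2. Genus 10

Let $C$ be the genus two curve $y^2=x^5-x$, which is smooth over $\mathbb Z[1/2]$. Here $x$ and $y$ have pole orders 2 and 5 at infinity. Let $Y$ be the smooth quadric $z_1z_3-z_0z_4=z_2^2$. For $(b,c)\in T=\mathbb A^2$ put
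$$\varphi_{b,c}=\big(1:x:x^2:y+x^3+bx^2+cx:xy+bx^3+cx^2\big).$$
The image lies on $Y$. The pole orders in $W$ are $0,2,4,6,7$, and (i) applies.

Products of two elements of $W$ give the orders $0,2,4$ and all orders from 6 to 14. Also $y=(y+x^3)-x\cdot x^2\in W^2$ has order 5. This gives $13=h^0(C,14\infty)$ distinct orders, so (ii) applies. Since $h^0(Y,2H)=14$, the curve is admissible.

Suppose that $\alpha\circ\varphi_{b,c}=\varphi_{b',c'}$ as in (iii). The space
$$W=\langle1,\ x,\ x^2,\ y+x^3,\ xy+bx^3\rangle$$
does not contain $x^3$, so $b=b'$. The curve spans $\mathbb P^4$, so with $\varepsilon=c'-c$ we must have
$$\alpha(z)=(z_0:z_1:z_2:z_3+\varepsilon z_1:z_4+\varepsilon z_2).$$
This changes the equation of $Y$ by $\varepsilon(z_1^2-z_0z_2)$, which forces $\varepsilon=0$. Thus every $I_t$ is finite, as required for $n=2$. The set $\mathbb Z^2$ is Zariski dense.

### 7.3. Genus 12

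The equations
$$\begin{gathered}
z_0z_4-z_1z_3+z_2^2=0,\qquad z_0z_5-z_1z_4+z_2z_3=0,\qquad z_0z_6-z_2z_4+z_3^2=0,\\
z_1z_6-z_2z_5+z_3z_4=0,\qquad z_2z_6-z_3z_5+z_4^2=0
\end{gathered}$$
define a smooth quintic del Pezzo threefold $Y\subset\mathbb P^6_{\mathbb Z}$ [IKTT2, §2.2].

For $(b,c_0,c_1,c_2)\in T=\mathbb A^4_{\mathbb Z}$, define polynomials in a variable $s$ by
$$l=s-b,\qquad m=1+l\cdot\big((b-1)s^3+c_2s^2+c_1s+c_0\big),$$
and put
$$\varphi(s)=\big(0:\ l:\ sl:\ s^2l:\ s^3l:\ s^4l+m:\ sm\big).$$
The first three equations of $Y$ hold by inspection. The fourth becomes
$$slm-sl(s^4l+m)+s^5l^2=0,$$
and the fifth is $s$ times the fourth. So $\varphi$ maps to $Y$.

We claim that the last six coordinates of $\varphi$ form a basis of the polynomials of degree at most 5, over any ring. The polynomials $l,sl,s^2l,s^3l$ form a basis of the kernel of the map
$$f\mapsto\big(\text{coefficient of }s^5\text{ in }f,\ f(b)\big).$$
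The remaining two coordinates map to $(1,1)$ and $(b-1,b)$. These vectors have determinant 1, which proves the claim.

So, in every characteristic, $\varphi$ embeds $\mathbb P^1$ as a rational normal quintic spanning the hyperplane $z_0=0$. The ideal of such a curve is generated by $z_0$ and quadrics. Hence the curve is admissible.

Distinct complex parameters give distinct curves. Indeed, on the curve we have $s=z_2/z_1$ and
$$\frac{z_6}{z_2}=\frac1{s-b}+(b-1)s^3+c_2s^2+c_1s+c_0.$$

An automorphism of $Y_{\mathbb C}$ taking one of these curves to another must preserve the hyperplane $z_0=0$. The group $\operatorname{Aut}(Y_{\mathbb C})=\mathrm{PGL}_2$ acts on $\mathbb P^6$ through the irreducible representation $\operatorname{Sym}^6$ [KPS, §5.1]. So the stabiliser of this hyperplane has dimension at most 2.

Thus $I_t$ is the preimage of an orbit of dimension at most 2 under the injective morphism $T_{\mathbb C}\to\operatorname{Hilb}(Y_{\mathbb C})$. It has dimension at most $2=n-2$. Finally, $T(\mathbb Z)=\mathbb Z^4$ is Zariski dense. This completes the proof of Theorem B. ∎
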